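# The singular unitary dual of the split groups $E_6$, $E_7$ and $E_8$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a split simply connected group of type $E_6$, $E_7$ or $E_8$ over a local field $F$ of characteristic zero. We classify the singular irreducible unitary representations of $G$, giving the analogue for these groups of the Howe–Li classification for classical groups. Apart from the trivial and minimal representations, they are parametrized by the unitary duals of $F^\times$, $SL_2(F)$, the trivial group and the metaplectic group $Mp_2(F)$. In particular, we lift the whole genuine unitary dual of $Mp_2(F)$ injectively to $E_7$ and to $E_8$.

## 1. Introduction

Fix a local field $F$ of characteristic zero and a nontrivial character $\psi$ of $F$. Simple algebraic groups are split and simply connected, and are identified with their $F$-points. A *representation* is a continuous unitary representation on a separable Hilbert space, possibly reducible. For $F=\mathbb C$ we put $Mp_2=SL_2$ and call all its representations genuine.

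Let $B=TN$ be a Borel subgroup of $G$. Call a representation $\pi$ **regular** if $\pi|_N$ is contained in a multiple of $L^2(N)$, and **singular** otherwise. For irreducible representations of $Sp_{2n}$, singular means rank less than $n$ in Howe's sense.

For $G=E_6,E_7,E_8$ there is a parabolic subgroup $R=LU$ with $U$ two-step nilpotent. The stabilizer in $L$ of a generic character of the centre of $U$ is, respectively,
$$S=Spin_7\rtimes F^\times,\qquad Spin_9\times SL_2,\qquad Spin_{13}.$$
If $\pi$ has rank at least two in the sense of Salmasian [S1], then
$$\pi|_R=\operatorname{Ind}_{SU}^R(\Psi\pi\otimes\omega_U)$$
for a representation $\Psi\pi$ of $S$, where $\omega_U$ is a Weil representation (§6). Let $\theta_d$ denote the classical theta lift from $SL_2$ or $Mp_2$ to $Spin_d$ (§5).

**Theorem A.** *For each row of the table and each irreducible parameter, there is a unique representation of $G$ with the indicated image under $\Psi$. It is irreducible.*

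| $G$ | representation | parameter | image under $\Psi$ | rank |
|---|---|---|---|---|
| $E_6$ | $\Theta_6(\chi)$ | character $\chi$ of $F^\times$ | $\chi$ | 2 |
| $E_7$ | $\Theta_7(\tau)$ | representation $\tau$ of $SL_2$ | $1\boxtimes\tau$ | 2 |
| $E_7$ | $\widetilde\Theta_7(\tau)$ | genuine representation $\tau$ of $Mp_2$ | $\theta_9(\tau)\boxtimes1$ | 3 |
| $E_8$ | $\Theta_8$ | none | $1$ | 2 |
| $E_8$ | $\widetilde\Theta_8(\tau)$ | genuine representation $\tau$ of $Mp_2$ | $\theta_{13}(\tau)$ | 3 |

*These representations, the trivial representation and the minimal representation are pairwise inequivalent. They are exactly the singular irreducible representations of $G$, and their restrictions to $N$ are disjoint from $L^2(N)$. Every irreducible representation of non-maximal rank is among them.*

In §10 we show that $\widetilde\Theta_n$ takes the unitary principal series of $Mp_2$ to the degenerate principal series of the Heisenberg parabolic. We also show that, for $F=\mathbb R$, the list contains every irreducible representation of Gelfand–Kirillov dimension less than $20$, $35$, $64$ respectively.

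### Previous results

For classical groups, the representations of low rank were classified by Howe [H], Li [L1, L2] and Scaramuzzi [Sc]. Salmasian defined rank for exceptional groups [S1] and treated rank one [S2]; see also [W, LS]. The minimal representations were constructed in [KS, T].

For real split $E_6$ and $E_7$, Salmasian [S3] proved that $\Psi$ is injective in rank two. He computed it on the unitary degenerate principal series and on one further representation. He left its image undetermined, and raised in particular the problem of the discrete series of $SL_2(\mathbb R)$.

Many individual small representations are known [DS, BSZ, GMV]. The theta correspondence for $SL_2\times E_7$ in $E_8$ is one-to-one, by Savin [Sav] over $\mathbb R$ and by Hanzer–Savin over $p$-adic fields (see the introduction of [Sav]). It presumably realizes the family $\Theta_7$; we do not use it. For real groups, unitarity can be decided algorithmically [ALTV], and Arthur packets are unitary [AIMV].

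### What is new

To my knowledge, the completeness of the list is new, including the image of Salmasian's map and the uniqueness of the rank two representation of $E_8$. So is the construction of $\widetilde\Theta_7$ and $\widetilde\Theta_8$ on the entire genuine unitary dual, supercuspidal representations included. The proof is the same for all $F$, including dyadic fields, and uses no computer calculation.

There is no larger exceptional group in which to place $E_8$ as a member of a dual pair. Instead we glue representations of two parabolic subgroups. Amalgams were used to construct representations by Torasso [T] and Sabourin [Sab], and the comparison of two parabolics goes back to Howe [H]. The new ingredient is a rigidity lemma for $SL_3$ (Lemma 3), which forces the relations that the two parabolics do not see.

## 2. Standard facts

We write $X_\gamma$ and $SL_2(\gamma)$ for the subgroups attached to a root $\gamma$. In type $E$ the simple roots are numbered along the chain $1,3,4,5,6,7,8$, with $2$ joined to $4$. For a set $I$ of simple roots, $N^I$ is the unipotent radical of the standard parabolic whose Levi factor has simple roots $I$. We write $\pi(C)'$ for the commutant of $\pi(C)$, and $\pi(C)''$ for the von Neumann algebra it generates.

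**(F1)** (Mackey [Ma].) Let $Z$ be a closed normal vector subgroup of $P$, and let $\xi\in\widehat Z$ have locally closed orbit. Induction is an equivalence from representations of the stabilizer $P_\xi$ on which $Z$ acts by $\xi$ to representations of $P$ whose $Z$-spectral measure is carried by $P\xi$. If $Z\subset P_1\subset P$ is closed and $P_1\xi$ is conull in $P\xi$, then restriction to $P_1$ corresponds to restriction to $P_1\cap P_\xi$.

**(F2)** (Stone–von Neumann, Weil [We].) Let $C$ act symplectically on a Heisenberg group $H$. The irreducible representation $\omega$ of $H$ with central character $\psi$ extends to $C\ltimes H$, possibly after passing to a double cover of $C$. The functor $\sigma\mapsto\sigma\otimes\omega$ is an equivalence onto the representations of $C\ltimes H$ with that central character. Here $\sigma$ is genuine if a cover is used.

No cover is needed if $C$ preserves a Lagrangian. None is needed on a simple factor whose long root $SL_2$ acts on the symplectic space by trivial representations and an even number $k$ of standard ones. This is because the cover is detected on that $SL_2$ [Mo].

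**(F3)** (Howe–Moore [HM].) A vector fixed by a root subgroup of a simple group is fixed by the whole group.

**(F4)** (Tits; see [Se, II.1.7].) The abstract group $G$ is the direct limit of its standard parabolic subgroups of semisimple rank at most two.

A homomorphism from $G$ to a unitary group is continuous if it is continuous on $B$. Indeed it is then continuous on the conjugate subgroup $\overline N$, hence on the open set $\overline NB$.

## 3. The Fourier–Jacobi functor

This functor appears in [KS, S1], and in smooth form in [W].

Let $G$ be simple of type $A$, $B$, $D$ or $E$ and of rank at least three, with highest root $\beta$. Let $Q=MH$ be the parabolic defined by $\beta^\vee$. Its radical $H$ is a Heisenberg group with centre $X_\beta$. Put $G_1=\ker(\beta|_M)$:

| $G$ | $E_8$ | $E_7$ | $E_6$ | $Spin_d$, $d\ge7$ | $SL_n$ |
|---|---|---|---|---|---|
| $G_1$ | $E_7$ | $Spin_{12}$ | $SL_6$ | $SL_2\times Spin_{d-4}$ | $SL_{n-2}\rtimes F^\times$ |

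By (F2), the Weil representation $\omega$ of $G_1H$ needs no cover, with one exception. (In type $E$ one has $k=12,8,6$.) The exception is the first factor $SL_2$ when $d$ is odd. There we replace $SL_2$ by $Mp_2$ and use genuine representations.

Let $a$ be a simple root with $\langle a,\beta^\vee\rangle=1$; it is unique outside type $A$. Then $Q=G_1H\rtimes a^\vee(F^\times)$. For a representation $\sigma$ of $G_1$, put
$$I(\sigma)=\operatorname{Ind}_{G_1H}^Q(\sigma\otimes\omega).$$
It acts on $L^2(F^\times;\mathcal H_\sigma\otimes\mathcal H_\omega)$. Writing $q^t=a^\vee(t)\,q\,a^\vee(t)^{-1}$, we have
$$(I(\sigma)(q)f)(t)=(\sigma\otimes\omega)(q^t)f(t),\qquad q\in G_1H.\tag{1}$$

By (F1) and (F2), $I$ is an equivalence onto the representations of $Q$ without $X_\beta$-fixed vectors. If $\pi$ is a representation of $G$ without fixed vectors, (F3) lets us define $J\pi$ by
$$\pi|_Q\cong I(J\pi).$$

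We use one existence theorem for exceptional groups.

**(F5)** ([KS, T].) In type $E$ there is a representation $\pi_{\min}$, the minimal representation, with $J\pi_{\min}=1$.

We iterate $J$, carrying along direct factors of type $A_1$. The simple roots of the successive groups are
$$E_6\to\{1,3,4,5,6\}\to\{3,4,5\}\to\{4\},$$
$$E_8\to E_7\to\{2,\dots,7\}\to\{2,3,4,5\}\cup\{7\}\to\{2\}\cup\{3\}\cup\{5\}\cup\{7\}.$$
For $E_6$ we forget the factor $F^\times$ before the last step. By (1), the rank of an irreducible $\pi$ in the sense of [S1] is the largest $r$ for which $J^r\pi$ is defined.

**Lemma 1.** *Put $N_1=N\cap G_1$.*

1. *If $\sigma|_{N_1}$ is contained in a multiple of $L^2(N_1)$, then $I(\sigma)|_N$ is contained in a multiple of $L^2(N)$.*
2. *If $\sigma|_{N_1}$ is disjoint from $L^2(N_1)$, then $I(\sigma)|_N$ is disjoint from $L^2(N)$.*
3. *A representation of $SL_2^k$ in which no factor has a fixed vector is regular.*

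*Proof.* By (1), $I(\sigma)|_N=\int^\oplus\sigma^t\otimes\omega^t\,dt$. The Plancherel formula for $H$ and induction in stages show that $L^2(N)$ is a multiple of $\int^\oplus L^2(N_1)\otimes\omega^t\,dt$. Intertwiners between such integrals commute with $X_\beta$ and $H$. They are therefore the fields $A_t\otimes1$, with $A_t$ an $N_1$-intertwiner. Conjugation by $a^\vee(t)$ preserves the class of $L^2(N_1)$, so the first two statements follow.

In the third, (F3) shows that the spectral measure of $F^k$ is carried by $(F^\times)^k$. It is quasi-invariant under the torus, whose orbits there are open. Hence it is absolutely continuous. ∎

Call a simple root $\alpha$ **dependent** for $\pi$ if $\pi(SL_2(\alpha))\subset\pi(N^{\{\alpha\}})''$. This holds, for example, if $SL_2(\alpha)$ acts trivially.

For $\pi=I(\sigma)$ and $m\in G_1$, formula (1) factors as $\pi(m)=\sigma^\sharp(m)\omega^\sharp(m)$. The two factors act in the fibre at $t$ by $\sigma(m^t)\otimes1$ and $1\otimes\omega(m^t)$. Let $H^\flat\subset H$ be the subgroup obtained by omitting the root $a$. Then
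$$\omega^\sharp(m)\in\pi(H)'',\qquad\text{and}\qquad \omega^\sharp(m)\in\pi(H^\flat)''\ \text{ if $m$ centralizes }X_{\beta-a}.\tag{2}$$
Indeed, $\pi(X_\beta)$ generates $L^\infty(F^\times)$, so both claims can be checked in the fibres. There $\omega(H)$ is irreducible, and the Schrödinger model shows that $\omega(X_{\beta-a})'=\omega(H^\flat)''$.

In simply laced types, the second claim applies to $N_1$, and to $SL_2(\alpha)$ for every simple root $\alpha$ of $G_1$ orthogonal to $a$.

**Lemma 2.** *Let $\pi=I(\sigma)$. Let $\alpha$ be a simple root of $G_1$, not belonging to a metaplectic factor, which is dependent for $\sigma$. Then $\alpha$ is dependent for $\pi$. If $G$ is simply laced and $\alpha\perp a$, then*
$$\pi(SL_2(\alpha))\subset\pi(N^{\{\alpha,a\}})''.$$

*Proof.* We have $N^{\{\alpha\}}=N_1^{\{\alpha\}}H$. Let $A$ commute with this group. It is decomposable, $A=(A_t)$, and by (2) it commutes with $\sigma^\sharp(N_1^{\{\alpha\}})$. So almost every $A_t$ commutes with $\sigma(N_1^{\{\alpha\}})\otimes1$, and hence with $\sigma(SL_2(\alpha))\otimes1$. Thus $A$ commutes with $\sigma^\sharp(SL_2(\alpha))$. By (2) it also commutes with $\omega^\sharp(SL_2(\alpha))$, which proves the first claim.

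For the second, repeat the argument with $N^{\{\alpha,a\}}=N_1^{\{\alpha\}}H^\flat$. ∎

In particular, **$\alpha$ is dependent for $\pi$ whenever $SL_2(\alpha)$ acts trivially on some $J^k\pi$.**

## 4. Rigidity

Let $K=SL_3(F)$ act on $F^3$. Let $P$ be the stabilizer of the line $Fe_1$, let $V$ be its unipotent radical, and let $C=SL(Fe_2+Fe_3)$.

**Lemma 3.** *Let $K$ act on a second countable locally compact group $\Gamma$, and let $\pi$ be a representation of $K\ltimes\Gamma$. Assume:*

* *(a) there is a representation $\zeta$ of $F^3$ without fixed vectors, with values in the centre of $\pi(\Gamma)''$, such that $\pi(k)\zeta(z)\pi(k)^{-1}=\zeta(kz)$;*
* *(b) $\pi(C)\subset\pi(V\Gamma)''$.*

*Then $\pi(K)\subset\pi(P\Gamma)''$. Moreover, any representation of $K\ltimes\Gamma$ on the same space that agrees with $\pi$ on $P\Gamma$ is equal to $\pi$.*

*Proof.* Together, $\pi$ and $\zeta$ form a representation of $K\ltimes(\Gamma\times F^3)$. Let $\xi(z)=\psi(z_1)$. Its $K$-orbit consists of all nontrivial characters of $F^3$, and its $P$-orbit is conull. Its stabilizers in $K$ and $P$ are $K_0=C\ltimes\overline V$ and $C$, where $\overline V$ is opposite to $V$.

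By (F1), $\pi$ is induced from a representation $\rho$ of $K_0\Gamma$. Since $\zeta$ takes values in $\pi(\Gamma)''$, (F1) identifies the inclusion $\pi(K\Gamma)'\subset\pi(P\Gamma)'$ with
$$\rho(K_0\Gamma)'\subset\rho(C\Gamma)'.$$
We show that both sides equal $\rho(\Gamma)'$.

Let $T_0=\{\operatorname{diag}(t,t^{-1},1)\}$. Then $P=C\cdot T_0V$, so $\pi|_{P\Gamma}$ is realized on $L^2(T_0V;\mathcal H_\rho)$. The group $T_0V$ acts by right translation. For $u\in\Gamma$ and $c\in C$ we have
$$(\pi(u)f)(x)=\rho(xux^{-1})f(x),\qquad(\pi(c)f)(tv)=\rho(tct^{-1})f(tc^{-1}vc).$$
Let $A\in\rho(\Gamma)'$. The constant operator $f\mapsto Af$ commutes with $\pi(V\Gamma)$, so by (b) it commutes with $\pi(C)$. The second formula then shows that $A$ commutes with $\rho(C)$.

Thus $C$ lies in the kernel of the conjugation action of $K_0$ on $\rho(\Gamma)'$. The normal closure of $C$ in $K_0\cong SL_2\ltimes F^2$ is all of $K_0$. So this action is trivial, which proves the first assertion.

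Now let $\pi_1$ agree with $\pi$ on $P\Gamma$. Conjugation by $\pi_1(k)$ and by $\pi(k)$ agree on $\pi(\Gamma)$, hence on $\pi(\Gamma)''$ and on $\zeta$. Therefore $\pi\oplus\pi_1$ satisfies (a) and (b), with $\zeta\oplus\zeta$. The operator exchanging the two summands commutes with $P\Gamma$. By the first assertion it commutes with $K$. ∎

**Corollary 4.** *Let $G$ be of type $E$, or $Spin_d$ with $d\ge8$. Let $a'$ be a long simple root adjacent to $a$; for $Spin_d$ take $a'=e_3-e_4$. If $SL_2(a')$ acts trivially on $J\pi_1$ and $J\pi_2$, then*
$$\operatorname{Hom}_G(\pi_1,\pi_2)=\operatorname{Hom}_{G_1}(J\pi_1,J\pi_2).$$

*Proof.* Put $\pi=\pi_1\oplus\pi_2$. Let $K$ have simple roots $a,a'$, and take $P=K\cap Q$ and $\Gamma=N^{\{a,a'\}}$. The group $X_\beta X_{\beta-a}X_{\beta-a-a'}$ is the standard $K$-module generated by $X_\beta$, so it is central in $\Gamma$. The restriction of $\pi$ to it gives (a). Lemma 2 gives (b), since $V\Gamma=N^{\{a'\}}$. Hence $\pi(G)''=\pi(Q)''$. ∎

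## 5. Spin groups

The following construction is Li's [L1]. We include the argument because we need it for reducible $\tau$.

**Lemma 5.** *Let $d\ge8$. Let $\tau$ be a representation of $SL_2$ if $d$ is even, and a genuine representation of $Mp_2$ if $d$ is odd. There is a unique representation $\theta_d(\tau)$ of $Spin_d$ with $J\theta_d(\tau)\cong\tau\boxtimes1$. Moreover, $\operatorname{Hom}(\theta_d\tau,\theta_d\tau')=\operatorname{Hom}(\tau,\tau')$.*

*Proof.* By Corollary 4, only existence needs proof. Write the quadratic space as $X\oplus V_0\oplus X^*$, where $X$ is the isotropic plane stabilized by $Q$. Let $W$ be a symplectic plane.

We use the mixed model of the Weil representation $\Omega$ of $Mp(W)\times Spin_d$. Its smooth vectors are Schwartz functions on $\operatorname{Hom}(X,W)$ with values in the Weil representation $\Omega_0$ attached to $V_0\otimes W$. The actions are as follows.

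* $Mp(W)$ acts by $(\Omega(h)\phi)(x)=\Omega_0(h)\phi(h^{-1}x)$.
* The Levi factor of $Q$ acts by normalized right translation on $x$, and through $SO(V_0)$ on the values.
* $H$ acts pointwise. At an invertible $x$ it acts irreducibly, with central character $z\mapsto\psi(z\det x)$.

Let $\mathcal H$ be the space of functions on the invertible $x$ that satisfy $\Phi(hx)=(\Omega_0\otimes\tau)(h)\Phi(x)$ and are square integrable modulo $SL(W)$. The same formulas give an action of $Q$ on $\mathcal H$. Evaluation at a point of determinant one identifies this representation with $I(\tau\boxtimes1)$.

For a Schwartz function $\phi$ and $v\in\mathcal H_\tau$, put
$$\Phi_{\phi,v}(x)=\int_{SL(W)}(\Omega(h)\phi)(x)\otimes\tau(h)v\,dh.$$
Unfolding gives
$$\langle\Phi_{\phi,v},\Phi_{\phi',v'}\rangle=\int_{SL(W)}\langle\Omega(h)\phi,\phi'\rangle\,\langle\tau(h)v,v'\rangle\,dh.\tag{3}$$

To justify the unfolding, let $h$ have Cartan component $\operatorname{diag}(s,s^{-1})$ with $|s|\ge1$, using the normalized absolute value. Then
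$$\int|\langle\Omega_0(h)\phi(h^{-1}x),\phi'(x)\rangle|\,dx=O\big(|s|^{-(d-4)/2}\,|s|^{-2}\big).$$
The first factor comes from dilation on $V_0$, and the second from dilation of one row of $x$. Haar measure is $O(|s|^2)\,d^\times s$, so the integral converges absolutely.

The $\Phi_{\phi,v}$ span a dense subspace of $\mathcal H$, as one sees by unfolding with $\phi$ compactly supported on invertible elements. By (3), the rule $g\Phi_{\phi,v}=\Phi_{\Omega(g)\phi,v}$ defines a unitary action of $Spin_d$ extending that of $Q$. It is continuous by the remark in (F4). ∎

For $n\ge3$, the groups $Spin_{2n}\subset Spin_{2n+1}$ share the roots $\beta=e_1+e_2$ and $a=e_2-e_3$. The larger Heisenberg group is the central product of the smaller one with the three-dimensional Heisenberg group having roots $e_1,e_2,\beta$. Thus (1) gives a natural isomorphism
$$J(\lambda|_{Spin_{2n}})\cong J\lambda\otimes\omega_1\tag{4}$$
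on the derived group of the smaller $G_1$. Here $\omega_1$ is the Weil representation on $L^2(F)$ of the factor $Mp_2$ with root $e_1-e_2$. The other factors act trivially on $\omega_1$.

**The representation (4) has no $SL_2(e_1-e_2)$-fixed vector.** Such a vector would give a nonzero Hilbert–Schmidt intertwiner, and hence a finite-dimensional subrepresentation of $\omega_1$. But a root group acts on $\omega_1$ by the multipliers $\psi(ux^2)$, which have no common eigenvector.

## 6. The second parabolic

Let $G$ be $SL_6$, $Spin_d$ with $d\ge9$, or of type $E$. Let $D$ be the simple factor of $G_1$ of rank greater than one. Write $\beta'$ for its highest root and $H'$ for its Heisenberg group.

The cocharacter $\beta^\vee+\beta'^\vee$ is dominant, and defines a standard parabolic $R=LU$. Each simple root outside $M$ pairs to $-1$ with $\beta'^\vee$, so it is a root of $L$. Hence $Q$ and $R$ generate $G$.

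Assign to a root $\gamma$ the type $(\langle\gamma,\beta^\vee\rangle,\langle\gamma,\beta'^\vee\rangle)$. We use the following subgroups.

* The centre $Z$ of $U$ has the roots of types $(2,0)$, $(1,1)$, $(0,2)$. The roots of the first and last types are $\beta$ and $\beta'$.
* The remaining roots of $U$ have types $(1,0)$ and $(0,1)$.
* The roots of type $(1,-1)$ form an abelian group $Y$, and $H'H=YU$.

For $c\in F$, let $\xi_c$ be the character of $Z$ that is $\psi$ on $X_\beta$, trivial on the roots of type $(1,1)$, and $x\mapsto\psi(cx)$ on $X_{\beta'}$. The commutator pairs the types $(1,-1)$ and $(1,1)$ perfectly into $X_\beta$. So every character of $Z$ equal to $\psi$ on $X_\beta$ is uniquely of the form $y\xi_c$ with $y\in Y$.

The representation $\omega$ is irreducible on $YU$, so its $Z$-spectrum is carried by a single orbit $Y\xi_c$. It also extends to $\beta'^\vee(F^\times)$, which multiplies $c$ by squares. Hence $c=0$. Tensoring with a representation $\sigma$ of $G_1$ now gives:

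(5) *The $Z$-spectrum of $\sigma\otimes\omega$ is carried by the orbits $Y\xi_c$, with $c$ distributed according to the spectral measure of $\sigma|_{X_{\beta'}}$.*

The next lemma is a case of Salmasian's purity theorem [S1]. This proof works for every $F$.

**Lemma 6.** *If $J\pi$ is defined, then $(J\pi)^D=J\pi_0$ for a subrepresentation $\pi_0$ of $\pi$. It is a spectral subspace of $\pi|_Z$.*

*Proof.* Use the Killing form to identify $\widehat Z$ with the sum of the opposite root spaces. Then $\xi_0$ is a root vector, while $\xi_c$ for $c\ne0$ is a sum of two orthogonal long root vectors. They are not conjugate, because the neutral elements $\beta^\vee$ and $\beta^\vee+\beta'^\vee$ of their $\mathfrak{sl}_2$-triples have different lengths.

By (5) and (F3), $I((J\pi)^D)$ is therefore the spectral subspace of $\pi|_Z$ belonging to $R\xi_0$. It is stable under both $Q$ and $R$. ∎

For the rest of this section and in §7, $G$ is one of the four groups below. We number the simple roots of $Spin_{12}$ as $2,\dots,7$, as in $E_7$. The column $b$ lists the simple roots outside $L$. For each $b$ we choose an adjacent simple root $b'$. In every case $a\perp b$, and $b'$ is orthogonal to $a$, $\beta$ and $\beta'$.

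| $G$ | $a$ | $b$ | $b'$ | $[L,L]$ | $S=L_{\xi_1}$ |
|---|---|---|---|---|---|
| $Spin_{12}$ | 6 | 4 | 2 | $Spin_6\times SL_2(2)\times SL_2(3)$ | $Spin_5\times SL_2(2)\times SL_2(3)$ |
| $E_6$ | 2 | 1, 6 | 3, 5 | $Spin_8$ | $Spin_7\rtimes F^\times$ |
| $E_7$ | 1 | 6 | 5 | $Spin_{10}\times SL_2(7)$ | $Spin_9\times SL_2(7)$ |
| $E_8$ | 8 | 1 | 3 | $Spin_{14}$ | $Spin_{13}$ |

Here is the verification of the last column. The factor $Spin_{2m}$ of $[L,L]$ acts on $Z$ by its vector representation, and the other factors act trivially. The weights $\beta,\beta'$ are opposite, so $\xi_1$ is anisotropic. The group $L$ scales the quadratic form by the character $\beta+\beta'=\sum_b\varpi_b$. The kernel of this character is $[L,L]$, except in $E_6$. There it also contains $(\alpha_1^\vee-\alpha_6^\vee)(F^\times)$, which fixes $\xi_1$.

Put $G_2=(G_1)_1$. Then $G_2=S\cap Q$, and it is obtained from $S$ by replacing $Spin_{2m-1}$ with $Spin_{2m-2}$. We record two features of this embedding.

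* For $Spin_{12}$, the subgroup $Spin_4\subset Spin_5$ is $SL_2(5)\times SL_2(7)$.
* In type $E$, the root $e_1-e_2$ of $Spin_{2m-1}$ is the neighbour of $a$. It is $4$, $3$, $7$ for $E_6$, $E_7$, $E_8$ respectively.

The character $\xi_1$ defines a nondegenerate alternating form on $U/Z$. Let $\omega_U$ be the corresponding irreducible representation of $U$. It extends to $SU$ by (F2). For $E_6$, the group $S$ preserves a Lagrangian. In the other three rows, the numbers $k$ for the simple factors are $(4,8,8)$, $(8,16)$ and $16$.

For a representation $\nu$ of $G_2$, put $\mathcal E(\nu)=\operatorname{Ind}_{G_2U}^{Q\cap R}(\nu\otimes\omega_U)$. This functor is fully faithful by (F1) and (F2).

**Lemma 7.** *For a suitable choice of the extension $\omega_U$, there are natural isomorphisms*
$$I(\sigma)|_{Q\cap R}\cong\mathcal E(J\sigma),\qquad\operatorname{Ind}_{SU}^R(\lambda\otimes\omega_U)|_{Q\cap R}\cong\mathcal E(\lambda|_{G_2}).$$
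*Here $\lambda$ is any representation of $S$, and $\sigma$ is any representation of $G_1$ for which $J\sigma$ is defined.*

*Proof.* The map $(\beta,\beta'):T\to(F^\times)^2$ is onto. So $(Q\cap R)\xi_1=TY\xi_1$ is conull in $\widehat Z$, and the second isomorphism follows from (F1).

Let $\omega'$ be the Weil representation of $G_2H'$. Induction in stages gives
$$I(\sigma)|_{Q\cap R}=\operatorname{Ind}_{G_2H'H}^{Q\cap R}(J\sigma\otimes\omega'\otimes\omega).$$
The representation $\omega'\otimes\omega$ is irreducible on $H'H=YU$. As in (5), its $Z$-spectrum is $Y\xi_1$. By (F1) it is induced from a representation of $G_2U$ that is irreducible on $U$ and has central character $\xi_1$.

That representation is $\omega_U$ twisted by a character of $G_2$. Outside type $E_6$ the group $G_2$ is perfect. In type $E_6$ the character extends to $S$, and we absorb it into $\omega_U$. Induction in stages now gives the first isomorphism. ∎

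By (5), $J^2\pi$ is defined exactly when the $Z$-spectrum of $\pi$ is carried by $R\xi_1$. In that case (F1) and (F2) define $\Psi\pi$ as in §1, and Lemma 7 gives
$$J^2\pi\cong(\Psi\pi)|_{G_2}.\tag{6}$$
Since $Q$ and $R$ generate $G$, the lemma also gives:

(7) *If $\sigma_0\subset J\pi$ is a subrepresentation and the subspace $J\sigma_0\subset\Psi\pi$ is $S$-stable, then $\sigma_0=J\pi_0$ for a subrepresentation $\pi_0\subset\pi$.*

## 7. The gluing theorem

**Theorem 8.** *Let $G$ be $Spin_{12}$, $E_6$, $E_7$ or $E_8$. Let $\sigma$ be a representation of $G_1$ such that $J\sigma$ is defined and each root $b'$ is dependent for $\sigma$.*

1. *If $\lambda$ is a representation of $S$ with $\lambda|_{G_2}\cong J\sigma$, there is a representation $\pi$ of $G$ with $J\pi\cong\sigma$ and $\Psi\pi\cong\lambda$.*
2. *Every representation $\pi$ of $G$ with $J\pi\cong\sigma$ satisfies $\pi(G)''=\pi(R)''$.*

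*Proof.* Put $\pi_Q=I(\sigma)$ and fix $b$. Let $K\subset G_1$ be the $SL_3$ with simple roots $b,b'$. Put
$$P=K\cap R,\qquad\Gamma=N^{\{a,b,b'\}}=(\Gamma\cap G_1)H^\flat.$$
We first check the hypotheses of Lemma 3 for $\pi_Q|_{K\Gamma}$.

The group $Z_0=X_{\beta'}X_{\beta'-b}X_{\beta'-b-b'}$ is the standard $K$-module generated by $X_{\beta'}$. It is therefore central in $\Gamma\cap G_1$. Let $\zeta=\sigma^\sharp|_{Z_0}$. It commutes with $\pi_Q(\Gamma)$, and by (2) its values lie in $\pi_Q(\Gamma)''$. It is $K$-covariant. It has no fixed vectors, because $J\sigma$ is defined. This proves (a).

Here $C=SL_2(b')$ and $V\Gamma=N^{\{a,b'\}}$, so (b) is the second assertion of Lemma 2.

Lemma 3 gives $\pi_Q(K)\subset\pi_Q(Q\cap R)''$ for each $b$. This proves part 2.

For part 1, let $\pi_R=\operatorname{Ind}_{SU}^R(\lambda\otimes\omega_U)$. By Lemma 7 we can realize $\pi_Q$ and $\pi_R$ on one Hilbert space so that they agree on $Q\cap R$.

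Let $g\in SL_2(a)\subset R$. It centralizes $K$ and normalizes $\Gamma$. Hence
$$x\longmapsto\pi_R(g)^{-1}\,\pi_Q(gxg^{-1})\,\pi_R(g)$$
is a representation of $K\Gamma$. It agrees with $\pi_Q$ on $P\Gamma$, since that group lies in $Q\cap R$ and is normalized by $g$. By Lemma 3 it agrees with $\pi_Q$ on $K$. Therefore
$$\pi_R(SL_2(a))\ \text{ commutes with }\ \pi_Q(SL_2(b)).\tag{8}$$

Every standard parabolic of semisimple rank at most two lies in $Q$ or in $R$, except those with simple roots $\{a,b\}$. Such a parabolic has the form
$$\big((SL_2(a)\times SL_2(b))\rtimes T'\big)\ltimes N^{\{a,b\}},$$
where $T'$ is generated by the other simple coroots. Apart from the commutation of the two $SL_2$'s, each defining relation of this semidirect product lies in $Q$ or in $R$. By (8), $\pi_Q$ and $\pi_R$ therefore define a homomorphism on this parabolic too.

These homomorphisms agree on the parabolics of semisimple rank at most one. By (F4) they define a representation of $G$ extending both $\pi_Q$ and $\pi_R$. ∎

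## 8. Proof of Theorem A: construction

We apply Theorem 8 repeatedly, allowing $\tau$ to be reducible. In each case $SL_2(b')$ acts trivially on $J\sigma$ or on $J^2\sigma$. So $b'$ is dependent for $\sigma$, by Lemma 2.

**The family $\Theta_6$.** Let $\sigma$ be the degenerate principal series of $SL_6$ on functions on $F^6\setminus0$ with $f(tx)=\chi(t)|t|^{-3}f(x)$. Restrict to the vectors $(1,y,z)$, with $y\in F^4$, and take the Fourier transform in $z$. Each fibre is a Schrödinger representation on $L^2(F^4)$. On it, $\operatorname{diag}(t,g,t)$ acts by
$$f(y)\mapsto\chi(t)|t|^{-3}f(t^{-1}yg).$$
Thus $J\sigma=\chi$, if $\omega$ is normalized by the case $\chi=1$. Gluing $\sigma$ to $\lambda=\chi$ gives $\Theta_6(\chi)$.

**The family $\Theta_7$.** Glue $\sigma=\theta_{12}(\tau)$ to $\lambda=1\boxtimes\tau$. This gives $\Theta_7(\tau)$, with $J\Theta_7(\tau)=\theta_{12}(\tau)$.

**The representation $\Theta_8$.** Glue the minimal representation of $E_7$ to $\lambda=1$.

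**The family $\widetilde\Theta_8$.** Let $\tau$ be genuine and $\lambda=\theta_{13}(\tau)$. The tensor product $\tau\otimes\omega_1$ is a representation of $SL_2$. By (4) and Lemma 5,
$$\lambda|_{Spin_{12}}\cong\theta_{12}(\tau\otimes\omega_1)\cong J\,\Theta_7(\tau\otimes\omega_1).$$
Gluing $\sigma=\Theta_7(\tau\otimes\omega_1)$ to $\lambda$ gives $\widetilde\Theta_8(\tau)$.

**The family $\widetilde\Theta_7$.** We first construct an auxiliary representation of $Spin_{12}$. Define $\theta_8$ on the $Spin_8$ with simple roots $\{2,3,4,5\}$ by taking $e_1-e_2$ to be the root $3$.

Let $\tau'$ be a representation of $SL_2(3)$. Consider the representation $\theta_8(\tau')\boxtimes1$ of $Spin_8\times SL_2(7)$. On its image under $J$, the group $SL_2(3)$ acts by $\tau'$ and the other three $SL_2$'s act trivially. We can therefore glue it to the representation $1\boxtimes1\boxtimes\tau'$ of $Spin_5\times SL_2(2)\times SL_2(3)$. This gives a representation $\kappa(\tau')$ of $Spin_{12}$ with $J\kappa(\tau')=\theta_8(\tau')\boxtimes1$.

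Now let $\tau$ be genuine and $\lambda=\theta_9(\tau)\boxtimes1$. By (4) and Lemma 5,
$$\lambda|_{Spin_8\times SL_2(7)}\cong\theta_8(\tau\otimes\omega_1)\boxtimes1\cong J\kappa(\tau\otimes\omega_1).$$
Gluing $\sigma=\kappa(\tau\otimes\omega_1)$ to $\lambda$ gives $\widetilde\Theta_7(\tau)$.

**Uniqueness and irreducibility.** Suppose $\Psi\pi_1$ and $\Psi\pi_2$ have the form given in one row of the table, and let $\pi=\pi_1\oplus\pi_2$. By (6) and (4), each $SL_2(b')$ acts trivially on $J^2\pi$ or $J^3\pi$. Lemma 2 and part 2 of Theorem 8 give
$$\operatorname{Hom}_G(\pi_1,\pi_2)=\operatorname{Hom}_S(\Psi\pi_1,\Psi\pi_2).$$
The right side is the space of intertwiners between the parameters; in the metaplectic rows this uses Lemma 5. This proves uniqueness, irreducibility and injectivity in each row. Different rows for the same group have different ranks.

**Singularity.** For each listed representation, a root group acts trivially on some $J^k\pi$. The regular representation of a unipotent group has no vector fixed by a root group. By Lemma 1, $\pi|_N$ is disjoint from $L^2(N)$.

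## 9. Proof of Theorem A: exhaustion

The first two steps concern representations that may be reducible.

**Step 1.** *Let $G$ be of type $E$ and let $J^2\pi$ be defined. Then the space of $Spin_{2m-2}$-fixed vectors in $J^2\pi$ is $J^2\pi_0$ for a subrepresentation $\pi_0$ of $\pi$.*

By (6) and (F3), this is the space of $Spin_{2m-1}$-fixed vectors in $\Psi\pi$, so it is $S$-stable. By Lemma 6 for $G_1$, it equals $J\sigma_0$ for a subrepresentation $\sigma_0$ of $J\pi$. Now apply (7).

**Step 2.** *Let $G=E_7$ and let $\mu=J^3\pi$ be defined. Then $SL_2(3)$ has no fixed vector in $\mu$. The groups $SL_2(2)$, $SL_2(5)$ and $SL_2(7)$ have the same space $\mu_0$ of fixed vectors, and $\mu_0=J^3\pi_0$ for a subrepresentation $\pi_0$ of $\pi$.*

Put $\sigma=J\pi$ and $\lambda=\Psi\pi$. We have two descriptions of $\mu$.

First, (6) and (4) give $\mu=J\lambda\otimes\omega_1$. So $SL_2(3)$ has no fixed vector, by §5. The factor $Spin_5$ acting on $J\lambda$ contains $SL_2(2)\times SL_2(5)$. By (F3), each of these two groups has fixed space
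$$\mu_0=(J\lambda)^{Spin_5}\otimes\omega_1.$$

Second, (6) for $Spin_{12}$ identifies $\mu$ with the restriction of $\Psi\sigma$. A different group $Spin_5$ acts on $\Psi\sigma$, and it contains $SL_2(5)\times SL_2(7)$. By (F3), $\mu_0$ is also the fixed space of this $Spin_5$, and of $SL_2(7)$. In particular, $\mu_0$ is a subrepresentation of $\Psi\sigma$.

Lemma 6 for $Spin_9$ gives a subrepresentation $\lambda_0\subset\lambda$ with $J(\lambda_0|_{G_2})=\mu_0$. It is stable under $SL_2(7)$, because it is a spectral subspace for a subgroup of $Spin_9$. Statement (7) for $Spin_{12}$ now gives $\sigma_0\subset\sigma$ with $J\sigma_0=\lambda_0|_{G_2}$. Statement (7) for $E_7$ gives $\pi_0$.

**Step 3.** Let $\pi$ be irreducible and nontrivial. We show that it is either in the list, or regular and of maximal rank.

Put $\sigma=J\pi$. By Lemma 6, either $G_1$ acts trivially on $\sigma$, or $\sigma$ has no fixed vectors. In the first case $\pi=\pi_{\min}$, by (F5) and Corollary 4.

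In the second case $\lambda=\Psi\pi$ is defined. By Step 1, either $Spin_{2m-1}$ acts trivially on $\lambda$, or it has no fixed vectors. If it acts trivially, §8 shows that $\pi$ is $\Theta_6(\chi)$, $\Theta_7(\tau)$ or $\Theta_8$.

We may therefore assume that
$$\mu=J^3\pi=J\lambda\otimes\omega_1$$
is defined.

*Type $E_6$.* By §5, $SL_2(4)$ has no fixed vector in $\mu$. By Lemma 1, $\pi$ is regular.

*Type $E_7$.* By Step 2, $\mu_0$ is either $0$ or $\mu$. If $\mu_0=0$, then $\pi$ is regular by Lemma 1. If $\mu_0=\mu$, then $Spin_5$ acts trivially on $J\lambda$, and by (1) the group $SL_2(7)$ acts trivially on $\lambda$. Lemma 5 gives $\lambda=\theta_9(\tau)\boxtimes1$. Hence $\pi=\widetilde\Theta_7(\tau)$.

*Type $E_8$.* Here $\mu=J^2\sigma$ is a representation of $SL_2(7)\times Spin_8$. By §5 it has no $SL_2(7)$-fixed vector. By (F3),
$$\mu^{Spin_8}=(J\lambda)^{Spin_9}\otimes\omega_1.$$
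By Lemma 6 for $Spin_{13}$, this space is $J(\lambda_0|_{Spin_{12}})$ for a subrepresentation $\lambda_0\subset\lambda$. By Step 1 for $E_7$, it is also $J^2\sigma_0$ for a subrepresentation $\sigma_0\subset\sigma$. Thus $J\sigma_0$ and $\lambda_0$ are the same subspace. By (7) and the irreducibility of $\pi$, the space $\mu^{Spin_8}$ is either $\mu$ or $0$.

If it is $\mu$, Lemma 5 gives $\lambda=\theta_{13}(\tau)$, and $\pi=\widetilde\Theta_8(\tau)$.

If it is $0$, then $J^3\sigma$ is defined and has no $SL_2(7)$-fixed vector. By Step 2 applied to $\sigma$, none of the four $SL_2$'s has a fixed vector in $J^3\sigma$. By Lemma 1, $\pi$ is regular.

In each case where $\pi$ lies in a family, its parameter is irreducible by §8. This completes the proof of Theorem A. ∎

## 10. Two consequences

**Proposition B.** *For $n=7,8$, the lifts under $\widetilde\Theta_n$ of the genuine unitary principal series of $Mp_2$ are exactly the representations $\operatorname{Ind}_{\overline Q}^G\chi$, where $\chi$ is a unitary character of the opposite Heisenberg parabolic.*

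*Proof.* We use the following fact twice. On the stabilizer of a Lagrangian, the Weil representation differs from the natural action in the induced model by a fixed unitary character.

Let $d=9$ or $13$. Let $P_1\subset Spin_d$ be opposite to the standard stabilizer of an isotropic line. In $Spin_d$, the set $QP_1$ is conull and $H\cap P_1$ is Lagrangian. Mackey's subgroup theorem and the Fourier transform along $X_\beta$ give
$$J(\operatorname{Ind}_{P_1}^{Spin_d}\eta)=\tau_\eta\boxtimes1.$$
Here $\tau_\eta$ is the principal series induced from $\eta$ times a fixed genuine character. Thus $\operatorname{Ind}_{P_1}^{Spin_d}\eta=\theta_d(\tau_\eta)$, and every genuine unitary principal series occurs as some $\tau_\eta$.

In $G$, the set $R\overline Q$ is conull. We have $R\cap\overline Q=L_0H'$, where $L_0\subset L$ is the stabilizer of the isotropic line $X_{\beta'}\subset Z$. The $Z$-spectrum of $\operatorname{Ind}_{L_0H'}^{L_0U}\chi$ is Lebesgue measure on the hyperplane of characters trivial on $X_{\beta'}$.

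The anisotropic characters in that hyperplane form a single conull $L_0$-orbit. For such a character $\xi$, the subspace $H'Z/Z\subset U/Z$ is Lagrangian. After conjugating $\xi$ to $\xi_1$, its stabilizer in $L_0$ becomes a conjugate of $P_1$ in $S$, multiplied by $SL_2(7)$ when $n=7$. By (F1) and induction in stages,
$$\Psi(\operatorname{Ind}_{\overline Q}^G\chi)=\operatorname{Ind}_{P_1}^{Spin_d}(\chi\varepsilon),$$
where $\varepsilon$ is a fixed unitary character and $SL_2(7)$ acts trivially when $n=7$.

On $P_1$, the character $\beta=-\beta'$ generates the algebraic characters. So $\chi\varepsilon$ runs through all unitary characters of $P_1$. The result follows from the uniqueness proved in §8. ∎

**Corollary C.** *Let $F=\mathbb R$. Every irreducible representation of $E_6$, $E_7$, $E_8$ of Gelfand–Kirillov dimension less than $20$, $35$, $64$ respectively appears in Theorem A.*

*Proof.* Let $\pi$ be irreducible and regular, and let $\mathcal I\subset\mathcal U(\mathfrak g)$ annihilate its smooth vectors. The Gelfand–Kirillov dimension of $\mathcal U(\mathfrak g)/\mathcal I$ is twice that of $\pi$, and is the dimension of a nilpotent orbit.

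A nonzero central element of $\mathcal U(\mathfrak n)$ acts on Kirillov's representations of $N$ by a nonzero polynomial. It therefore acts injectively on the smooth vectors of any multiple of $L^2(N)$. Every nonzero ideal of $\mathcal U(\mathfrak n)$ meets the centre, so $\mathcal I\cap\mathcal U(\mathfrak n)=0$.

For $E_6$, the orbit thus has dimension at least $\dim\mathfrak n=36$. The smallest orbit dimensions are $0,22,32,40$, so its dimension is at least $40$.

For $E_7$ and $E_8$, every $\operatorname{ad}\mathfrak n$-invariant in $\mathcal U(\mathfrak b)$ lies in $\mathcal U(\mathfrak n)$ [J]. Every nonzero ideal of $\mathcal U(\mathfrak b)$ contains a nonzero such invariant. Hence $\mathcal I\cap\mathcal U(\mathfrak b)=0$, and the orbit has dimension at least $\dim\mathfrak b$, which is $70$ or $128$. ∎
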